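# Exactly solvable first-passage percolation, the four-state Potts model and the uniform exploration of CLE₄

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give length zero to the open edges of the critical random-cluster model with $q=4$ on $\mathbb Z^2$, and independent exponential lengths to the closed edges. The passage time from a vertex to the boundary is computed exactly in every finite simply connected domain. In the plane, the passage time from $0$ to $x$ is $\frac14\log\log|x|$ plus an explicit fluctuation. Taking the recent convergence theorems for this model as input, we show that passage times from the boundary, multiplied by $4\pi^{-2}\log(1/\delta)$, converge to the conformally invariant distances of CLE₄.

## 1. Introduction

We study first-passage percolation on the critical random-cluster model with cluster weight $q=4$, the graphical representation of the four-state Potts model. Open edges have length zero, closed edges have exponential lengths, and paths may run in any direction. Our aim is to find the law of the passage times from the boundary, on the lattice and in the scaling limit.

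The loops of this model are now known to converge to the conformal loop ensemble CLE₄ [ADHLM2], following the convergence of the six-vertex height function to the Gaussian free field (GFF) [DKLM, ADHLM1]. Werner and Wu [WW] constructed the *uniform exploration* of CLE₄, a conformally invariant growth process that assigns a time to each loop. Wang and Wu [WaW] coupled it to the GFF. Kammerer, Kavvadias, Miller and Tian [KKMT] proved that these times are the distances to the boundary in a conformally invariant metric, which also appears in unpublished work of Sheffield, Watson and Wu.

The loops of CLE₄ do not touch, so convergence of the loops does not tell us whether a lattice model sees this distance. As far as we know, the question was open for the Potts and loop models. The closest earlier work concerns the GFF on a metric graph, for which Lupu and Werner [LW] found a Lévy transformation and conjectured a relation to the CLE₄ metric; see also [AS].

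We show that the passage times from the boundary converge, jointly with the loops, to the times of the uniform exploration. The normalization is explicit.

This rests on an exact solution. Given the number $k$ of clusters around a vertex, its passage time $T$ to the boundary satisfies $e^{-8T}\sim\mathrm{Beta}(\frac12,k)$, whatever the shape of the domain. Exact solutions were known for directed models [BC], and exact return-time laws for certain non-oriented ones [RSS]. For critical planar models with independent lengths, asymptotics and Gaussian limits are proved in [KZ, DLW, Y]. Our lengths are dependent, and the limit law is not Gaussian.

The main tool is an identity for the turning of loops. It is proved by flipping one edge, as for parafermionic observables [S], whose $q=4$ version is used in [D]. The identity yields an approximate lattice version of the Lévy transformation of [LW]. We identify the limit by iterating the two-valued sets of [ASW], in the spirit of [AS].

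**Outline.** In §2 we define the model and state the main results. In §3 we prove the turning identity and solve the model. In §4 we count nested loops and treat the whole plane. In §5 we take the scaling limit. The proofs of three results from §4 and §5 are given in §6. In §7 we show that the passage times satisfy a star–triangle relation.

**Future directions.** We do not prove convergence of the passage time between two loops. This would require the growth process in doubly connected domains. It would also be interesting to treat lengths that are not exponential.

## 2. Passage times in the random-cluster model

### 2.1. The model

Write $\Lambda_n=[-n,n]^2$. A *domain* is a finite set $V\subset\mathbb Z^2$ with connected complement. We do not require $V$ to be connected. Let $E(V)$ and $\partial V$ be the sets of edges with two and with exactly one endpoint in $V$.

The critical $q=4$ measure with free boundary conditions is
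$$\phi_V(\omega)\propto 2^{|\omega|}\,4^{k(\omega)},\qquad \omega\subset E(V),$$
where $k(\omega)$ is the number of clusters. The edges of $\partial V$ are closed. We write $\phi$ for the unique infinite-volume measure [DST].

Given $\omega$, open edges have length $0$ and closed edges have independent exponential lengths of mean $1$. The *passage time* $T$ between two sets of vertices is the infimum of the lengths of the paths joining them. We set $T_V(z)=T(z,\mathbb Z^2\setminus V)$.

### 2.2. Loops

The boundaries of the clusters form loops on the medial lattice. We orient each loop with its cluster on the left. At the midpoint of an edge, a loop turns by a right angle: to the left if the edge is closed, and to the right if it is open.

Put $s_\ell=1$ if $\ell$ is counterclockwise, that is, the outer boundary of a cluster, and $s_\ell=-1$ otherwise. Then
$$\#\{\text{left turns of }\ell\}-\#\{\text{right turns of }\ell\}=4s_\ell. \tag{2.1}$$
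By Euler's formula there are $2k(\omega)+|\omega|-|V|$ loops, so
$$\phi_V(\omega)\propto 2^{\#\text{loops}}. \tag{2.2}$$

Let $U_\ell$ be the set of vertices enclosed by $\ell$. Let $N_z$ be the number of loops around $z$, and $K_z$ the number of counterclockwise ones. Then $N_z=2K_z-1$. For $e\in\partial V$, exactly one loop $\ell_e$ passes through the midpoint of $e$. It is counterclockwise and outermost, because the complement of $V$ is connected.

For a medial loop $\gamma$, let $\phi^\gamma$ be the law of the loops inside $\gamma$, with weight (2.2). If $V$ is connected, then $\phi_V=\phi^\gamma$ for a clockwise loop $\gamma$, the *boundary loop* of $V$. For counterclockwise $\gamma$, the law $\phi^\gamma$ is a free measure on a subgraph of the dual lattice.

With independent uniform signs $\xi_\ell$, the function $h=\sum_\ell\xi_\ell 1_{U_\ell}$ is the six-vertex height function of [BKW], read at the vertices.

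### 2.3. The scaling limit of the loops

On $\delta\mathbb Z^2$ we write $\langle g,f\rangle=\delta^2\sum_z g(z)f(z)$. We normalize the GFF in an open set $O$ so that its covariance is $G_O(x,y)\sim\pi^{-2}\log(1/|x-y|)$. The height gap usually called $2\lambda$ is then $1$.

We use the results of [ADHLM1, ADHLM2] in the following form.

**(CLE)** If $\gamma_\delta$ converges uniformly, up to parametrization, to the boundary of a Jordan domain $D$, then the loops of $\phi^{\gamma_\delta}$ converge in law to nested CLE₄ in $D$. That is, in a suitable coupling the macroscopic loops are matched bijectively and converge uniformly.

**(GFF)** Suppose that the interiors of the $\gamma_\delta$ are uniformly bounded and converge to $O$ in the Carathéodory sense. For $f\in C_c^\infty(O)$, the variable $\langle h,f\rangle$ converges in law to a centred Gaussian of variance $G_O(f,f)$.

Statement (GFF) assumes no regularity of the boundary. We need this generality only in Lemma 5.2, and we do not prove it. A reader who takes from those papers only the case of uniformly approximated Jordan domains should read Theorem 2.3 as conditional on (GFF). Theorem 2.1 uses neither statement, and Theorem 2.2 uses only (CLE) in a square.

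### 2.4. Main results

**Theorem 2.1.** *Let $V$ be a domain and $z\in V$. Given $K_z=k$, the passage time $T_V(z)$ has the law of*
$$\sum_{j=1}^k\frac{E_j}{4(2j-1)},$$
*where the $E_j$ are independent standard exponentials. Equivalently, $e^{-8T_V(z)}$ has the law $\mathrm{Beta}(\frac12,k)$.*

**Theorem 2.2.** *Under $\phi$, as $|x|\to\infty$,*
$$T(0,x)-\tfrac14\log\log|x|\ \Longrightarrow\ -\tfrac14\log\big(\pi^2|Z_1Z_2|\big),$$
*where $Z_1,Z_2$ are independent standard Gaussians.*

Now let $D$ be a Jordan domain. Let $V_\delta\subset\delta\mathbb Z^2$ be connected domains whose boundary loops $\gamma_\delta$ converge uniformly to $\partial D$, and put
$$L_\delta=\pi^{-2}\log(1/\delta).$$
For $z\in D$, let $\ell_\delta(z)$ be the outermost loop around the vertex nearest to $z$. Let $\tau_\delta(z)$ be $4L_\delta$ times the passage time from the complement of $V_\delta$ to the cluster bounded by $\ell_\delta(z)$.

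In the continuum, let $\ell(z)$ be the outermost CLE₄ loop around $z$. Let $\tau(z)$ be its time in the uniform exploration, normalized to be a standard exponential.

**Theorem 2.3.** *For any $z_1,\dots,z_m\in D$, the family $(\ell_\delta(z_i),\tau_\delta(z_i))_{i\le m}$ converges in law to $(\ell(z_i),\tau(z_i))_{i\le m}$.*

By [KKMT], $\tau(z)$ is the distance from $\partial D$ to $\ell(z)$ in the CLE₄ metric.

### 2.5. Example

Let $V$ consist of two neighbours $z$ and $w$, so that $K_z=1$. The edge $zw$ is open with probability $1/3$, and then $T_V(z)$ is the least of six exponentials. If it is closed, a path leaves $z$ either directly or through $w$. Hence
$$\mathbb P(T_V(z)>s)=\tfrac13e^{-6s}+\tfrac23\,e^{-3s}\cdot\tfrac12\big(3e^{-s}-e^{-3s}\big)=e^{-4s},$$
as for a single vertex.

## 3. The exact solution

### 3.1. The turning identity

For $\alpha:V\to\mathbb R$, define
$$a_\ell=\sum_{z\in U_\ell}\alpha(z),\qquad S_\ell=\sin a_\ell\prod_{\ell'\ne\ell}\cos a_{\ell'}.$$

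**Lemma 3.1.** *For every domain $V$ and every $\alpha$,*
$$\phi_V\Big[\sum_{e\in\partial V}S_{\ell_e}\Big]=4\,\phi_V\Big[\sum_\ell S_\ell\Big].$$

*Proof.* Put $b_\ell=s_\ell a_\ell$. This is the sum over $z$ of $\alpha(z)$ times the winding number of $\ell$ around $z$. We have $s_\ell S_\ell=\sin b_\ell\prod_{\ell'\neq\ell}\cos b_{\ell'}$.

By (2.1), $4\sum_\ell S_\ell=\sum_e\Theta_e$. Here $\Theta_e$ is the sum of $\pm s_\ell S_\ell$ over the passages of loops $\ell$ through the midpoint of $e$, with the sign $+$ for a left turn. For $e\in\partial V$ we have $\Theta_e=S_{\ell_e}$. It remains to show that $\phi_V[\Theta_e]=0$ for $e\in E(V)$.

Fix the other edges. There are two passages at $e$, and they turn the same way. In one state of $e$ they belong to distinct loops, with values $b_1,b_2$. In the other they belong to one loop made of the same oriented medial edges, with value $b_1+b_2$. The direction of the turns is opposite in the two states, and by (2.2) the first state has twice the weight of the second. Up to a common factor, the two states together contribute
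$$2(\sin b_1\cos b_2+\cos b_1\sin b_2)-2\sin(b_1+b_2)=0. \qquad\square$$

Let $B_z$ be the number of edges $e\in\partial V$ with $z\in U_{\ell_e}$.

**Corollary 3.2.** *For all $n$, we have $\phi_V[B_z;\,N_z=n]=4n\,\phi_V[N_z=n]$.*

*Proof.* Take $\alpha=\theta1_{\{z\}}$ in Lemma 3.1, divide by $\sin\theta$, and compare the coefficients of $\cos^{n-1}\theta$. $\square$

### 3.2. The growth process

Let $\sigma(z)$ be the passage time from $\mathbb Z^2\setminus V$ to the cluster bounded by the outermost loop around $z$. Put
$$W_s=\{z\in V:\sigma(z)>s\}.$$

Suppose that $\ell$ is counterclockwise. Every edge leaving $U_\ell$ starts in the cluster bounded by $\ell$, and this cluster is crossed in zero time. So $\sigma$ does not depend on the lengths inside the outermost loops.

By lack of memory, $W_s$ therefore evolves as follows, given $\omega$. Each edge $e\in\partial W_s$ rings at rate one. When it rings, we *reveal* the loop $\ell_e$ and remove $U_{\ell_e}$ from $W_s$. Let $\mathcal F_s$ record the rings and the revealed loops up to time $s$.

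**Lemma 3.3.** *The set $W_s$ is a domain. Given $\mathcal F_s$, the configuration in $W_s$ has law $\phi_{W_s}$, the configuration inside each revealed loop $\ell$ has law $\phi^\ell$, and these configurations are independent.*

*Proof.* We induct on the number of rings. The next edge to ring and the time of its ring are independent of the unrevealed configuration. The set $U_{\ell_e}$ is connected and adjacent to the complement of $W_s$, so the complement stays connected. Given $\ell_e$, all edges leaving $U_{\ell_e}$ are closed, and the weight (2.2) factors over the inside and the outside of $\ell_e$. $\square$

For $z\in W_s$, the loops around $z$ in $W_s$ are exactly the loops around $z$ in $V$.

### 3.3. Proof of Theorem 2.1

A vertex $z\in W_s$ is removed at a rate equal to $B_z$, computed in $W_s$. By Lemma 3.3 and Corollary 3.2,
$$\frac{d}{ds}\mathbb P(\sigma(z)>s,\ N_z=n)=-\mathbb E\big[1_{z\in W_s}\,\phi_{W_s}[B_z;N_z=n]\big]=-4n\,\mathbb P(\sigma(z)>s,\ N_z=n).$$
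Therefore
$$\text{given } N_z,\ \text{the time } \sigma(z) \text{ is exponential of rate } 4N_z. \tag{3.1}$$
If $K_z=1$, then $T_V(z)=\sigma(z)$ and we are done.

If $K_z=k>1$, then $z$ lies in a hole of the outermost cluster around it. The vertices of this hole form a domain $V'$, and $T_V(z)=\sigma(z)+T_{V'}(z)$. Given $V'$ and $\sigma(z)$, the configuration in $V'$ has law $\phi_{V'}$, and the closed edges of $E(V')\cup\partial V'$ have independent exponential lengths.

By induction on $k$, the law of $T_{V'}(z)$ given $V'$, $\sigma(z)$ and $K_z=k$ is the stated law for $k-1$. Together with (3.1), this proves the first assertion.

Finally, $e^{-2E_j/(2j-1)}$ has the law $\mathrm{Beta}(j-\frac12,1)$. The product of these independent variables over $j\le k$ has the law $\mathrm{Beta}(\frac12,k)$. $\square$

## 4. Nested loops and the whole plane

### 4.1. Counting loops

Let $X_j(z)$ be the number of loops around $z$ that lie in $z+\Lambda_{2^j}$ but, if $j\geq1$, not in $z+\Lambda_{2^{j-1}}$. Here distances are in lattice units. Let $M_n$ be the number of loops around $0$ that lie in $\Lambda_n$.

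**Lemma 4.1.**

1. *Under $\phi$ and under every $\phi^\gamma$, we have $\mathbb E[X_j(z)^4]\le C$.*
2. *Under $\phi$, we have $M_n/\log n\to\pi^{-2}$ in $L^2$.*
3. *If $\gamma$ is a loop at mesh $\delta$ in a fixed bounded set, then*
$$\phi^\gamma\Big[\sum_\ell\langle1_{U_\ell},f\rangle^2\Big]\le C\langle f,f\rangle,\qquad \phi^\gamma\Big[\sum_\ell|\langle1_{U_\ell},f\rangle|^3\Big]\le C\|f\|_\infty^3 .$$
4. *Under $\phi_{V_\delta}$, we have $N_z/L_\delta\to1$ in $L^1$, uniformly for $z$ in compact subsets of $D$.*

See §6.1 for the proof.

### 4.2. Proof of Theorem 2.2

Let $T_n(y)$ be the passage time from $y$ to the complement of $y+\Lambda_n$. Let $V$ be the set of vertices of $\Lambda_n$ not joined to the complement of $\Lambda_n$ by an open path. This is a domain, and given $V$ its configuration has law $\phi_V$.

With probability tending to one, $0\in V$. Then $T_n(0)=T_V(0)$ and $M_n-1\le 2K_0-1\le M_{n+1}$. Lemma 4.1(2) gives $K_0/\log n\to1/(2\pi^2)$ in probability. As $k\to\infty$, the variable $k\cdot\mathrm{Beta}(\frac12,k)$ converges in law to $Z^2/2$. Theorem 2.1 now gives
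$$T_n(0)-\tfrac18\log\log n\ \Longrightarrow\ -\tfrac14\log(\pi|Z|). \tag{4.1}$$

Take $n=\lfloor|x|_\infty/3\rfloor$. Given the two domains obtained from $\Lambda_n$ and $x+\Lambda_n$, their configurations are independent. So (4.1) holds jointly for $T_n(0)$ and $T_n(x)$, with independent limits. Clearly $T(0,x)\ge T_n(0)+T_n(x)$.

Fix $\eta>0$. By the estimate (RSW) of §6.1, there is an $R$ such that, with probability at least $1-\eta$, an open circuit in $\Lambda_{Rn}$ surrounds both $0$ and $x$. On this event, $T(0,x)\le T_{2Rn}(0)+T_{2Rn}(x)$.

We have $T_{2Rn}(0)\ge T_n(0)$, and by (4.1) both have the same limit law under the same centring. Their difference therefore tends to zero in probability, and the same holds at $x$. Thus $T(0,x)-T_n(0)-T_n(x)\to0$ in probability. $\square$

## 5. The scaling limit

We now work in $V_\delta$ and index $W_t$ and $\mathcal F_t$ by the rescaled time $t=4L_\delta s$.

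### 5.1. A Lévy transformation

Define
$$m_{\delta,t}(z)=\begin{cases}1-\tau_\delta(z)&\text{if }\tau_\delta(z)\le t,\\ -t&\text{otherwise,}\end{cases}\qquad r_{\delta,t}=\sum_{\ell\text{ unrevealed at time }t}\xi_\ell1_{U_\ell},$$
and put $g_{\delta,t}=m_{\delta,t}+r_{\delta,t}$. Thus $g_{\delta,0}=h$. The next result shows that this evolution asymptotically preserves the conditional law of the field.

**Proposition 5.1.** *For real $f\in C_c^\infty(D)$ and $0\le s\le t$, as $\delta\to0$,*
$$\mathbb E\Big[e^{i\langle g_{\delta,t},f\rangle}-e^{i\langle g_{\delta,s},f\rangle}\,\Big|\,\mathcal F_s\Big]\longrightarrow0\quad\text{in }L^1.$$

*Proof.* Put $a_\ell=\langle1_{U_\ell},f\rangle$. Averaging over the signs replaces $e^{i\langle g_{\delta,u},f\rangle}$ by
$$Y_u=e^{i\langle m_{\delta,u},f\rangle}\prod_{\ell\text{ unrevealed}}\cos a_\ell .$$
Write the product as $P_uQ_u$, where $P_u$ collects the loops inside revealed loops and $Q_u$ collects the loops of $W_u$.

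Between rings, $\dot Y_u=-i\langle1_{W_u},f\rangle Y_u$. Each $e\in\partial W_u$ rings at rate $1/(4L_\delta)$, and a ring replaces the factor $\cos a_{\ell_e}$ by $e^{ia_{\ell_e}}$. Hence $\mathbb E[Y_t-Y_s\mid\mathcal F_s]$ equals
$$i\int_s^t\mathbb E\Big[e^{i\langle m_{\delta,u},f\rangle}P_u\Big(\frac1{4L_\delta}\sum_{e\in\partial W_u}S_{\ell_e}-\langle1_{W_u},f\rangle Q_u\Big)\,\Big|\,\mathcal F_s\Big]du,$$
where $S_\ell$ is computed in $W_u$.

Condition on $\mathcal F_u$. By Lemmas 3.3 and 3.1, the first term in the parentheses may be replaced by $L_\delta^{-1}\sum_\ell S_\ell$, summed over the loops of $W_u$. For these loops,
$$|S_\ell-a_\ell Q_u|\le|\sin a_\ell-a_\ell\cos a_\ell|\le\tfrac13|a_\ell|^3,\qquad \sum_\ell a_\ell=\delta^2\sum_{z\in W_u}f(z)N_z .$$
After the replacement, the quantity inside the expectation is therefore bounded in modulus by
$$\mathcal E=\frac1{3L_\delta}\sum_\ell|a_\ell|^3+\delta^2\sum_z|f(z)|\,\Big|\frac{N_z}{L_\delta}-1\Big|,$$
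where the sums now run over all loops and vertices of $V_\delta$. By Lemma 4.1(3) and (4), $\mathbb E[\mathcal E]\to0$. $\square$

### 5.2. The unrevealed field

Let $A_{\delta,t}$ be the union of $\gamma_\delta$ and the loops revealed by time $t$. It is connected, since each revealed loop meets $\gamma_\delta$ or an earlier loop at the midpoint of the edge that rang.

**Lemma 5.2.** *Consider a sequence of outcomes of the process up to time $t$, with $\delta\to0$. Suppose that $A_{\delta,t}$ converges in the Hausdorff metric to a set $A$ of zero area. Then, for $f\in C_c^\infty(D)$,*
$$\mathbb E\big[e^{i\langle r_{\delta,t},f\rangle}\mid\mathcal F_t\big]\longrightarrow e^{-\frac12G_{D\setminus A}(f,f)}.$$

See §6.2 for the proof.

### 5.3. Labelled explorations

Fix an integer $t_0\geq1$ and a countable dense set $\mathcal Z\subset D$. In the next definition, $t$ runs over the dyadic numbers in $[0,t_0]$.

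**Definition 5.3.** Let $\Phi$ be a GFF in $D$. A *labelled exploration* of $\Phi$ consists of:

- a filtration $(\mathcal G_t)$;
- adapted increasing compact connected sets $A_t\subset\overline D$ of zero area, with $A_0=\partial D$, which avoid $\mathcal Z$;
- standard exponential variables $\tau(z)$, $z\in\mathcal Z$, such that $\tau(z)\wedge t$ is $\mathcal G_t$-measurable.

We require the following.

1. The function $\tau\wedge t$ is constant on each component of $D\setminus A_t$. A component on which $\tau<t$ is called *stopped*, and it does not change at later times. The other components are called *active*.
2. Let $m_t$ equal $1-\tau$ on stopped components and $-t$ on active ones. Given $\mathcal G_t$, the field $\Phi-m_t$ is a GFF in $D\setminus A_t$.

When $\tau(z)<t_0$, we write $O(z)$ for the stopped component containing $z$.

Wang and Wu [WaW] coupled the uniform exploration with a GFF so that it is a labelled exploration; see also [AS, §6]. In their coupling $A_t$ is the closure of the union of $\partial D$ and the loops of time at most $t$, and $O(z)$ is the interior of $\ell(z)$.

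**Proposition 5.4.** *In a labelled exploration, $\tau(z)\wedge t_0$ is a measurable function of $\Phi$. So is $O(z)$ on the event $\tau(z)<t_0$. These functions are the same for all labelled explorations.*

See §6.3 for the proof.

### 5.4. Proof of Theorem 2.3

Choose $\mathcal Z$ containing $z_1,\dots,z_m$. The following objects are tight:

- the loops, by (CLE);
- the times $\tau_\delta(z)$, $z\in\mathcal Z$, which converge in law to standard exponentials by (3.1) and Lemma 4.1(4);
- the compact sets $A_{\delta,t}$;
- the field $g_{\delta,t_0}$, in the space $H^{-2}$ of a large square, by Lemma 4.1(3) and the bound $|m_{\delta,t_0}|\le1+t_0$.

Pass to a subsequence along which they converge jointly, and realize the convergence almost surely. Denote the limits by $\ell(z)$, $\tau(z)$, $A_t$ and $\Phi$. Let $\mathcal G_t$ be generated by the $A_s$, $s\le t$, and the $\tau(z)\wedge t$. We check that this is a labelled exploration.

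The sets $A_t$ are connected and increasing. The set $A_{\delta,t}$ does not enter any outermost loop, so $A_t$ avoids the interior of every $\ell(z)$. These interiors cover almost all of $D$, so $A_t$ has zero area.

For small $\delta$, a compact connected subset of $D\setminus A_t$ lies either inside one revealed loop or in one component of $W_t$. This gives condition (1), with $O(z)$ the interior of $\ell(z)$. It also gives $m_{\delta,t}\to m_t$ boundedly and almost everywhere.

Let $F$ be a bounded continuous function of finitely many generators of $\mathcal G_t$, and let $F_\delta$ be its lattice counterpart. By Proposition 5.1,
$$\mathbb E\big[F_\delta\,e^{i\langle g_{\delta,t_0}-m_{\delta,t},f\rangle}\big]=\mathbb E\Big[F_\delta\,\mathbb E\big[e^{i\langle r_{\delta,t},f\rangle}\mid\mathcal F_t\big]\Big]+o(1).$$
By Lemma 5.2 and bounded convergence,
$$\mathbb E\big[F\,e^{i(\Phi-m_t,f)}\big]=\mathbb E\big[F\,e^{-\frac12G_{D\setminus A_t}(f,f)}\big].$$
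This is condition (2). The case $t=0$ shows that $\Phi$ is a GFF in $D$.

By Proposition 5.4, the times $\tau(z_i)\wedge t_0$ and the loops $\ell(z_i)$ with $\tau(z_i)<t_0$ have the same joint law as in the uniform exploration. Since $t_0$ is arbitrary, every subsequential limit of $(\ell_\delta(z_i),\tau_\delta(z_i))_{i\le m}$ has the stated law. $\square$

## 6. Proofs from Sections 4 and 5

### 6.1. Proof of Lemma 4.1

We use two results of [DST, Theorems 3–5]. Below, $c$ and $C$ denote positive constants that may change from line to line.

**(RSW)** Let $r\ge C$. Given any configuration outside $\Lambda_{2r}\setminus\Lambda_r$, this annulus contains an open circuit around $\Lambda_r$ with probability at least $c$. The same holds for a dual circuit.

By the FKG inequality, the probability of an open crossing of the annulus is then at most $1-c$, even if some edges are conditioned to be closed.

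**(Mix)** Let $2r\le R$. Changing the boundary condition on $\Lambda_R$ changes the probability of an event in $\Lambda_r$ by a relative error at most $C(r/R)^c$.

(1) By duality we may assume that $\gamma$ is clockwise. Restrict the configuration to an annulus, and explore one at a time the clusters that meet its inner boundary. After each crossing cluster is found, another exists with conditional probability at most $1-c$. So the number of crossing clusters has an exponential tail.

A loop counted by $X_j(z)$ bounds a cluster that crosses one of a bounded number of annuli of size comparable to $2^j$. Each cluster has at most two loops around $z$. This proves (1).

(2) Write $X_j=X_j(0)$. Let $X_j^{(k)}$ count only the loops that avoid $\Lambda_{2^{j-k}}$. If $X_j\ne X_j^{(k)}$, an open path crosses at least $k-C$ dyadic annuli. By (RSW), (1) and Hölder's inequality,
$$\|X_j-X_j^{(k)}\|_2\le C2^{-ck}. \tag{6.1}$$
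For $i<j$, take $k=\lfloor(j-i)/2\rfloor$ and apply (Mix) to $X_i$ and $X_j^{(k)}$. This gives $|\mathrm{Cov}(X_i,X_j)|\le C2^{-c(j-i)}$. Hence $\mathrm{Var}(M_{2^J})\le CJ$.

To find the mean, consider the free measure on $\Lambda_{2^J}$. Let $Y$ be the number of loops that surround $\Lambda_{2^{J-k}}$. By (1), (Mix) and (6.1), which also holds for this measure,
$$\mathbb E[Y]=\sum_{j=J-k+1}^J\phi[X_j]+O(1),$$
uniformly in $J$ and $k$.

In nested CLE₄, the logarithms of the conformal radii of successive loops around $0$ have independent, identically distributed decrements, with mean $\pi^2$ and finite variance [SSW]. Fix $k$ and let $J\to\infty$. By (CLE), (1), Koebe's theorem and renewal theory, every limit point of $\mathbb E[Y]$ is $k\pi^{-2}\log2+O(1)$, uniformly in $k$.

Splitting the scales into blocks of length $k$ and letting $k\to\infty$ gives $\phi[M_{2^J}]/J\to\pi^{-2}\log2$. This proves (2), since $M_n$ is increasing in $n$.

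(3) By (1), the expected number of loops around both $x$ and $y$ is at most $C\big(1+\log^+(1/(|x-y|\vee\delta))\big)$. This kernel has bounded row sums with respect to the weight $\delta^2$, which gives the first bound. For the second,
$$\sum_\ell|\langle1_{U_\ell},f\rangle|^3\le C\|f\|_\infty^3\,\delta^2\sum_z\ \sum_{j:\,2^j\le C/\delta}X_j(z)\,(\delta2^j)^4,$$
and we apply (1).

(4) Choose the largest $J$ such that the lattice box of radius $2^{J+2}$ around $z$ lies in $V_\delta$. By (Mix), the law of $\sum_{j\le J}X_j(z)$ has bounded density with respect to its law under $\phi$. So (2) applies to this sum. The number of remaining scales is bounded, and by (1) they contribute $O(1)$ in mean. $\square$

### 6.2. Proof of Lemma 5.2

Call the interiors of the revealed loops and the components of $W_t$ *cells*. By Lemma 3.3, given $\mathcal F_t$, the field $r_{\delta,t}$ is a sum of independent height functions, one for each cell.

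Since $A$ has zero area, $f$ can be approximated in $L^2$ by smooth functions with compact support in $D\setminus A$. By Lemma 4.1(3) and the bound $G_{D\setminus A}(f,f)\le C\|f\|_2^2$, it is enough to treat such functions. Thus we assume that $f$ is supported in compact connected sets $C_1,\dots,C_p$ with nonempty interiors, lying in distinct components $O_1,\dots,O_p$ of $D\setminus A$. Each $O_i$ is simply connected because $A$ is connected.

The boundary of a cell lies within $O(\delta)$ of $A_{\delta,t}$, and $A_{\delta,t}$ enters a cell by at most $O(\delta)$. So the cell containing $C_i$, viewed from a point of $C_i$, converges to $O_i$ in the Carathéodory sense. If these cells are distinct, the lemma follows from (GFF) and independence.

Suppose that, along a subsequence, $C_i$ and $C_j$ lie in the same cell. By duality we may assume that its boundary loop is clockwise. The extremal distance between $C_i$ and $C_j$ in the cell tends to infinity, since otherwise Koebe's theorem would give $O_i=O_j$. They are therefore separated by a crosscut of the cell whose length tends to zero.

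Reveal the outermost loops of the cell that enclose a vertex within $2\delta$ of this crosscut, and remove their interiors. By (RSW), the diameter of the removed set tends to zero in probability. As in Lemma 3.3, the remaining components carry independent free measures.

Doing this for each pair $i,j$ puts the sets $C_i$ in distinct components without changing the Carathéodory limits. We are back in the first case. $\square$

### 6.3. Proof of Proposition 5.4

We recall the two-valued sets of [ASW, Proposition 2]. Let $\Psi$ be a GFF in a simply connected open set $O$, and let $a,b>0$ with $a+b\ge1$. There is a unique thin local set $\mathbb A_{-a,b}$ of $\Psi$, connected to $\partial O$, whose harmonic function takes only the values $-a$ and $b$. It is a measurable function of $\Psi$.

At a fixed point $z$, the value is $b$ with probability $a/(a+b)$. Moreover [ASW, §6],
$$\mathbb E\log\frac{\mathrm{CR}(z,O)}{\mathrm{CR}(z,O\setminus\mathbb A_{-a,b})}=\pi^2ab, \tag{6.2}$$
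where $\mathrm{CR}$ denotes the conformal radius.

Fix a dyadic $\varepsilon=2^{-n}<1$. We first make a construction that depends only on $\Phi$. Start with $\mathbb A_{-\varepsilon,1}$ in $D$. In each component of value $-\varepsilon$, take the set $\mathbb A_{-\varepsilon,1}$ of the zero-boundary field there, and repeat.

Let $k_\varepsilon(z)$ be the first step at which $z$ falls in a component of value $1$, and let $O_\varepsilon(z)$ be that component. Then
$$\mathbb P(k_\varepsilon(z)>k)=(1+\varepsilon)^{-k}. \tag{6.3}$$

*Claim.* For $k\varepsilon\le t_0$, every active component at time $k\varepsilon$ is a component that received the value $-\varepsilon$ at each of the first $k$ steps.

We induct on $k$, the case $k=0$ being trivial. Put $s=k\varepsilon$, condition on $\mathcal G_s$, and let $O$ be an active component. Then $\Psi=\Phi+s$ is a GFF in $O$.

By Definition 5.3, $A_{s+\varepsilon}\cap O$ is a thin local set of $\Psi$, connected to $\partial O$. Its harmonic function is $-\varepsilon$ on active components, and a constant $v\in[1-\varepsilon,1)$ on each stopped one.

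In each stopped component, add the set $\mathbb A_{-\varepsilon-v,\,1-v}$ of the zero-boundary field there. This set exists because its width is $1+\varepsilon$. The union is a thin local set of $\Psi$, connected to $\partial O$, with values $-\varepsilon$ and $1$. By uniqueness it equals $\mathbb A_{-\varepsilon,1}$. The active components were not changed, which proves the claim.

The claim gives $\tau(z)\wedge t_0\le(\varepsilon k_\varepsilon(z))\wedge t_0$. The left side has mean $1-e^{-t_0}$. By (6.3), the right side has mean
$$(1+\varepsilon)\big(1-(1+\varepsilon)^{-t_0/\varepsilon}\big),$$
which tends to $1-e^{-t_0}$ as $\varepsilon\to0$. Therefore $\tau(z)\wedge t_0$ is the $L^1$ limit of $(\varepsilon k_\varepsilon(z))\wedge t_0$, a function of $\Phi$ alone.

Now suppose that $\tau(z)<t_0$, and consider the step at which the component of $z$ is stopped. Inside $O(z)$ we added $\mathbb A_{-\varepsilon-v,\,1-v}$. With conditional probability $(\varepsilon+v)/(1+\varepsilon)\ge1-\varepsilon$, the point $z$ receives the upper value. Its component is then $O_\varepsilon(z)$, and it lies in $O(z)$.

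By (6.2), the added set lowers the logarithm of the conformal radius at $z$ by $\pi^2(\varepsilon+v)(1-v)\le2\pi^2\varepsilon$ on average. Hence $O_\varepsilon(z)\to O(z)$ in probability in the Carathéodory sense. So $O(z)$ is also a function of $\Phi$ alone. $\square$

## 7. The star–triangle relation

We end with a local symmetry of the model, which was not needed above. An analogous invariance holds for the pseudo-metric of [LW].

Say that an edge has *angle* $\lambda\in(0,\pi)$ if it has weight $2\lambda/(\pi-\lambda)$ when open and weight $1$ when closed, and its length when closed is exponential of rate $\lambda$. Clusters have weight $4$. Up to a scaling of lengths, the model of §2 has all angles equal to $\pi/2$.

**Proposition 7.1.** *Suppose that a finite graph contains a triangle $z_1z_2z_3$, in which the edge opposite $z_i$ has angle $\lambda_i$, and $\lambda_1+\lambda_2+\lambda_3=\pi$. Replace it by a star whose edge to $z_i$ has angle $\mu_i=\pi-\lambda_i$. Then the joint law of the passage times between the original vertices is unchanged.*

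*Proof.* The triangle or star affects the rest of the graph only through its three internal distances, whose zeros record which $z_i$ it connects. Write these distances as $d(z_i,z_j)=x_i+x_j$ with $x_i\ge0$.

On each face of the orthant, the weighted law of $(x_1,x_2,x_3)$ is a constant times $e^{-\sum_i\mu_ix_i}$ times Lebesgue measure. For the star we include a factor $4$ when the centre is isolated. Put $\rho=2\mu_1\mu_2\mu_3/(\lambda_1\lambda_2\lambda_3)$. Up to symmetry, the constants are as follows.

| Face | Triangle | Star |
|---|---|---|
| $x_1,x_2,x_3>0$ | $2\lambda_1\lambda_2\lambda_3$ | $4\mu_1\mu_2\mu_3$ |
| $x_1,x_2>0=x_3$ | $\lambda_1\lambda_2$ | $2\mu_1\mu_2\mu_3/\lambda_3$ |
| $x_1>0=x_2=x_3$ | $2\lambda_1$ | $4\mu_1\mu_2\mu_3/(\lambda_2\lambda_3)$ |
| $x_1=x_2=x_3=0$ | $4$ | $8\mu_1\mu_2\mu_3/(\lambda_1\lambda_2\lambda_3)$ |

For the triangle, the factor $2$ in the first row is a Jacobian. In the second row, the edge $z_1z_2$ is longer than $x_1+x_2$. In the third, the edge $z_2z_3$ is open and $x_1$ is the lesser of the other two lengths. The last row is the identity $v_1v_2+v_1v_3+v_2v_3+v_1v_2v_3=4$ for $v_i=2\lambda_i/\mu_i$.

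In every row the star entry is $\rho$ times the triangle entry. $\square$
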